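\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\E{\mathbb{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\fD{\mathfrak{D}}
\DeclareMathOperator\tr{tr}

\begin{document}

\title[Form factor of large Fourier graphs]{Form factor of large Fourier graphs: the first correction to the random matrix limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81Q50, 34B45, 60B20}

\begin{abstract}
The form factor of a quantum graph is a sum over pairs of periodic orbits. For complete Fourier graphs, Berkolaiko recovered the random matrix prediction from this sum after leaving out the orbits with short stretches between self-intersections. We evaluate the full sum at times below the Heisenberg time. We prove that for a graph with $B$ bonds it differs from the prediction by an explicit term of order $B^{-2}$. The non-universal part of this term has the Kravtsov--Mirlin form and comes entirely from the orbits of periods one and two.
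\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Bohigas, Giannoni and Schmit \cite{BGS} says that a classically chaotic system has the spectral correlations of a large random matrix. Quantum graphs \cite{KS,Tan} are a standard testing ground for it, because their form factor is an exact finite sum over pairs of periodic orbits. With time-reversal symmetry, the expected limit at rescaled times $\tau<1$ is that of the Gaussian Orthogonal Ensemble (GOE),
\begin{equation}\label{eq:goe}
K(\tau)=2\tau-\tau\ln(1+2\tau).
\end{equation}

The first terms of (\ref{eq:goe}) come from the diagonal approximation \cite{Berry} and from Sieber--Richter pairs \cite{SR,BSW}. M\"uller {\em et al\/} \cite{MHBHA} derived the whole series semiclassically, and Berkolaiko \cite{B06} carried their scheme over to complete Fourier graphs. His general diagram formula was inferred from examples. The scheme also omits the orbits with short stretches between self-intersections, whose contribution he found to be absolutely divergent in the limit of large graphs.

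Supersymmetric calculations \cite{GA,PW} give (\ref{eq:goe}) as well, but they are not mathematical proofs; see the review \cite{BG}. Maltsev and Osman \cite{MO} proved the analogue of the diagonal approximation for graphs with random topology or random vertex matrices, at times up to $B^{1/3}$ and $B^{1/4}$ respectively. For related Hermitian models, convergence to GOE statistics has now been established. These include random regular graphs \cite{OAI,HHW} and the weakly disordered Anderson model \cite{YY}, and a general criterion is given in \cite{BH}. Those theorems identify the limit. The first system-dependent deviation from it was predicted, for disordered conductors, by Kravtsov and Mirlin \cite{KM}.

We prove both the limit and the first deviation for the model of \cite{B06}. The graph and its vertex matrices are deterministic, no orbit is omitted, and there is no averaging over time. The main new idea is that the Laplacian in the bond phases commutes exactly with the generator of Dyson's Brownian motion. A single approximate identity between the two operators can therefore be raised to an arbitrary power. This expresses the form factor through short orbits, up to any power of $1/B$.

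Section~\ref{sec:setup} describes the model and states the theorem. Section~\ref{sec:past} collects known facts. In section~\ref{sec:vectors} we estimate the eigenvectors, and in section~\ref{sec:method} we use the estimates to sum the long orbits. Section~\ref{sec:concl} compares the outcome with \cite{B06}.

\section{Spectral statistics of complete Fourier graphs}\label{sec:setup}

\subsection{The model}

The graph has $N$ vertices and all $B=N^2$ directed bonds $(x,y)$, loops included. The nonzero elements of the bond scattering matrix are
\[
S_{(v,y),(x,v)}=N^{-1/2}e^{2\pi ixy/N}.
\]
For a non-directed bond $e=\{b,\bar b\}$, let $P_e$ be the coordinate projection onto $b$ and $\bar b$. It has rank one for a loop and rank two otherwise. The quantum map is $U=DS$, where $D=\sum_ee^{i\varphi_e}P_e$ and $\varphi_e$ is the wavenumber times the length of $e$.

The lengths are rationally independent. By Weyl's theorem, the average over the wavenumber is then the expectation $\E$ over independent uniform phases $\varphi_e$. As in \cite{B06}, the form factor is
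\[
K_N(n)=B^{-1}\E|p_n|^2,\qquad p_n=\tr U^n,\qquad \tau=n/B .
\]

\subsection{The result}

\begin{theorem}\label{thm:main}
Fix $\delta,\epsilon>0$. Uniformly over integers $N^\epsilon\le n\le(1-\delta)N^2$,
\begin{equation}\label{eq:main}
K_N(n)=2\tau-\tau\ln(1+2\tau)+\frac{38}{3}\,\frac{\tau^2(1+\tau)}{(1+2\tau)^2}\,\frac1{N^4}+O(N^{-5+\epsilon}).
\end{equation}
\end{theorem}

The correction equals $-\frac{19}6\tau^2K''(\tau)B^{-2}$. It does not vanish for $0<\tau<1$, so the rate of convergence is exactly $B^{-2}$.

\subsection{Notation}

We fix a small $\varepsilon\in(0,1/100)$. We write $X\lesssim Y$ if $|X|\le CY$ with $C$ independent of $N$. An event is {\em overwhelming\/} if it fails with probability $O(B^{-\nu})$ for every $\nu$. We write $X\prec Y$ if $|X|\le B^\gamma Y$ is overwhelming for every $\gamma>0$. Our quantities and their Lipschitz constants are bounded by powers of $B$. Hence such bounds hold simultaneously in the spectral parameters, and they pass to time integrals and to moments.

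The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $|X|_\infty$ is the largest modulus of an entry. Norms of maps on matrices refer to $\|\cdot\|_2$ unless we say otherwise. Put $\cD X=\sum_eP_eXP_e$, and let $\fD$ be the range of $\cD$. Let $QX=X-B^{-1}(\tr X)1$, and let $\Pi$ be the projection onto the $N$ loops.

\subsection{Symmetric form of the quantum map}

Let $J$ be bond reversal and $O=\frac12(1+J)+\frac i2(1-J)$. Since $S^T=JSJ$ and $O^2=J$, the unitary matrix $\Sigma_0=OSO^{-1}$ is symmetric. It satisfies $|\Sigma_0|_\infty\le2N^{-1/2}$. The map $U$ is similar to
\begin{equation}\label{eq:V}
V=R\Sigma R,\qquad R=\sum_ee^{i\varphi_e/2}P_e,
\end{equation}
with $\Sigma=\Sigma_0$. We take the phases uniform modulo $4\pi$.

We also need small perturbations of $\Sigma_0$. Call a symmetric unitary $\Sigma$ {\em admissible\/} if $|\Sigma|_\infty\le3N^{-1/2}$ and $\|\Sigma-\Sigma_0\|\le B^{-\varepsilon/5}$. Write $\E_\Sigma$ for the phase average in (\ref{eq:V}). All estimates are uniform over admissible $\Sigma$.

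Define $\cM_-f=\cD(\Sigma f\bar\Sigma)$ and $\cM_+f=\cD(\Sigma f\Sigma)$ on $\fD$. Both are contractions, and $\cM_-$ commutes with $Q$. We claim that
\begin{equation}\label{eq:gap}
\|(Q\cM_-)^2\|+\|\cM_+\|\lesssim B^{-\varepsilon/5}.
\end{equation}
It suffices to treat $\Sigma_0$, and conjugation by $O$ replaces $\Sigma_0,\bar\Sigma_0$ with $S,S^*$. On diagonal matrices $\cM_-$ is then the classical transition matrix, whose square is the projection onto constants. For $b\ne\bar b$, $\cM_-$ sends the matrix unit $E_{b\bar b}$ to a multiple of $E_{\bar bb}$, and $\cM_+$ sends $E_{bb}$ to a multiple of $E_{\bar b\bar b}$. Both multiples have modulus $1/N$. On the span of all $E_{b\bar b}$, $\cM_+$ consists of blocks $(N^{-1}e^{4\pi ixy/N})_{x,y}$, of norm at most $\sqrt{2/N}$. This proves (\ref{eq:gap}).

\section{Past results}\label{sec:past}

\subsection{The circular ensemble}

For the Circular Orthogonal Ensemble (COE) of size $B$, put $\chi(n)=\E_{\rm COE}|p_n|^2$. Then $\chi$ is even, $\chi(0)=B^2$, and for $1\le n\le B$
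\begin{equation}\label{eq:coe}
\chi(n)=2n-\sum_{j=1}^n\frac{n}{j+(B-1)/2}=BK(\tau)-\frac{\tau^2K''(\tau)}{6B}+O(B^{-3}).
\end{equation}
The first equality is in \cite{HKSSZ}. The second follows from the midpoint Euler--Maclaurin formula and $K''=-4(1+\tau)/(1+2\tau)^2$; see also \cite{FS}.

A COE matrix is $gg^T$ with $g$ Haar unitary, and $p_m$ is a centred $2m\sqrt B$-Lipschitz function of $g$. An $L$-Lipschitz function on $U(B)$ is sub-Gaussian with variance $O(L^2/B)$ \cite[Theorem 5.17]{Meckes}. Thus $p_m\prec m$ in the COE.

\subsection{Diagonal approximation for short orbits}

The following count is of a standard kind; compare \cite{MO}.

\begin{lemma}\label{lem:short}
On the Fourier graph, for $1\le m\le N^{1/4}$, we have $p_m\prec\sqrt m$ and
\[
\E|p_m|^2=2m-\delta_{m,1}-2\delta_{m,2}+O(m^4/N).
\]
\end{lemma}

\begin{proof}
The moment $\E|p_m|^{2q}$ is a sum over pairs of $q$-tuples of closed walks having the same multiset of non-directed bonds. Each term has modulus $N^{-qm}$. At most $(qm)^{2j}N^{qm-j}$ tuples visit exactly $qm-j$ vertices. A partner is determined by a pairing of the bond ends at every vertex and by $q$ initial directed bonds, so there are at most $(2qm)^{q+j}$ partners. These tuples contribute at most $(2qm)^q(2q^3m^3/N)^j$. Summing over $j$ gives the first claim.

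For $q=1$, the terms with $j\ge1$ give $O(m^4/N)$. When $j=0$, the partners are the shifts of the walk and of its reversal, and all have the same amplitude. There are $2m$ of them if $m\ge3$, two if $m=2$, and one if $m=1$.
\end{proof}

\subsection{The difficulty with long orbits}

An orbit of period $\tau N^2$ visits a typical vertex about $\tau N$ times, so counting of this kind cannot reach Theorem~\ref{thm:main}. We let the phases diffuse instead, and use the following consequence of the matrix martingale inequality \cite{BGM}. If $M_t$ is a continuous matrix martingale of dimension polynomial in $B$, with $M_0=0$, then
\begin{equation}\label{eq:mart}
\|\langle M,M^*\rangle\|+\|\langle M^*,M\rangle\|\prec\sigma^2
\quad\Longrightarrow\quad \sup_t\|M_t\|\prec\sigma .
\end{equation}

\section{Eigenvectors of the quantum map}\label{sec:vectors}

\subsection{Resolvent bounds}

For $|z|=e^{-\eta}<1$, put
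\[
G=\frac{1+zV}{1-zV},\qquad Y=\operatorname{Re}G\ge0,\qquad
\Lambda=N^{-1/2}+(B\eta)^{-1/2},\qquad\theta=\Lambda+\eta .
\]
The matrices $G$ and $Y$ are symmetric. For $\eta\le1$, let $\rho=\rho(z)$ be the sum of $Y$ over the points on the ray of $z$ with moduli $e^{-2^j\eta}$, where $j\ge0$ and $2^j\eta\le2$. The corresponding scalar inequality shows that $1+|G|\lesssim\rho$. By Poisson's formula, $\rho$ is an integral of $Y(w)$ over $|w|=|z|$ against a positive measure of mass $O(\ln(2/\eta))$.

We also use a {\em product rule\/}. If $|z|=|z'|=e^{-\eta}$, then $G(z)G(z')$ and $G(z)\bar G(z')$ are integrals of $G(w)$ and $\bar G(w)$ over $|w|=e^{-\eta/2}$ against measures of mass $O(1/\eta)$. This follows from partial fractions and Cauchy's formula.

\begin{lemma}\label{lem:local}
Fix $\varepsilon_1\in(0,1/10)$. Let $B^{-1+\varepsilon_1}\le\eta\le1$, $|z|=|z'|=e^{-\eta}$ and $\rho'=\rho(z')$. Then
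\begin{equation}\label{eq:local}
|G-1|_\infty\prec\Lambda,\qquad \tr(G-1)\prec N+\eta^{-1},\qquad
\|\Pi\rho\Pi\|\prec\theta^{1/2}/\eta .
\end{equation}
Moreover, simultaneously for all matrices $X$,
\begin{equation}\label{eq:mix}
\|\cD(\rho^{1/2}X\rho'^{1/2})\|_2^2\prec\frac1\eta\|X\|_2^2,\qquad
\|Q\cD(\rho^{1/2}X\rho'^{1/2})\|_2^2\prec\frac\theta\eta\|X\|_2^2 .
\end{equation}
\end{lemma}

In particular $\tr\rho\prec B$, $\|\rho\|\prec1/\eta$, $\rho_{ab}\prec\delta_{ab}+\Lambda$ and $(\rho^2)_{aa}\prec1/\eta$.

The proof uses stochastic characteristics \cite{vSW}. Its observables are analogous to those used for the Anderson model in \cite{YY} and in the works of OpenAI and of Black, Drogin and Hern\'andez described there.

\begin{proof}
Let the phases be stationary Brownian motions, $d\varphi_e=\sqrt2\,d\beta_e$. Move $z$ and $z'$ radially with $d\eta=-dt$, starting from $\eta=10\ln B$. Put $Z=zD$ and $\Gamma=(\Sigma^{-1}-Z)^{-1}$, so that $G-1=2zR\Gamma R$. Primes refer to $z'$, and $\zeta=z\bar z'$. It\^o's formula and unitarity give
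\begin{gather}
d\Gamma=i\sqrt2\sum_e\Gamma ZP_e\Gamma\,d\beta_e-2\Gamma Z^2(\cD\Gamma)\Gamma\,dt,\label{eq:dGamma}\\
(1-\zeta)\,\Gamma\bar\Gamma'=1+\Gamma Z+\bar Z'\bar\Gamma' .\label{eq:ward}
\end{gather}
Within bounds in this proof, $\eta$ means $\min(\eta,1)$. Every drift and noise coefficient carries a factor $|z|$, which we suppress; it makes the range $\eta>1$ integrable. We apply (\ref{eq:mart}) on dyadic ranges of $\eta$.

Fix $0<\gamma<\varepsilon_1/10$. Stop when $|\Gamma|_\infty$ or $|\Gamma'|_\infty$ reaches $\Lambda_1=B^\gamma\Lambda$. Let $|X|_*$ be the largest Euclidean norm of a row or column of $X$. Up to the stopping time, (\ref{eq:ward}) gives $|\Gamma|_*^2\lesssim1/\eta$, and $\|\Gamma\|\lesssim1/\eta$ always holds. By Schur's test, the map $f\mapsto\cD(XfX')$ on $\fD$ has norm $O(|X|_*|X'|_*)$ in every entrywise $\ell^p$ norm.

{\em Step 1: two-resolvent maps.} Define $\cT_-f=\cD(\Gamma f\bar\Gamma')$ and $\cT_+f=\cD(\Gamma f\Gamma')$ on $\fD$. The covariations of the two factors are $2\zeta\cT_-^2\,dt$ and $-2\cT_+ZZ'\cT_+\,dt$ respectively. The other drift terms have norm $O(\Lambda_1\eta^{-2})$ by Schur's test.

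A typical noise coefficient is $f\mapsto\cD(\Gamma ZP_e\Gamma f\bar\Gamma')$, and
\[
\sum_e\|\cD(\Gamma ZP_e\Gamma f\bar\Gamma')\|_2^2
\lesssim\Lambda_1^2\|\Gamma f\bar\Gamma'\|_2^2
\lesssim\Lambda_1^2\eta^{-3}\|f\|_2^2 .
\]
The last step is Schur's test with $|\Gamma^*\Gamma|_*\lesssim\eta^{-3/2}$. The other coefficients and all the adjoints have the same form. Hence the martingale parts have norm $\prec\Lambda_1/\eta$.

By (\ref{eq:ward}), the blocks of $\cT_-$ between the identity and the traceless matrices have norm $O(\Lambda_1/\eta)$. So $Q\cT_-Q$ solves $\dot T=2\zeta T^2$ up to an integrated error $\prec\Lambda_1/\eta$. The exact solution $Q\cM_-(1-\zeta Q\cM_-)^{-1}$ is bounded, by (\ref{eq:gap}). Since $\int\Lambda_1\eta^{-1}dt$ is polynomially small, Gronwall's inequality and continuity show that the difference is $\prec\Lambda_1/\eta$. For $\cT_+$ we compare with zero in the same way. Thus, overwhelmingly and for some $c>0$,
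\begin{equation}\label{eq:T}
\|Q\cT_-\|+\|\cT_-Q\|\le\kappa:=C+B^\gamma\Lambda_1/\eta,\qquad
\|\cT_+\|\le\min(\kappa,B^{-c}/\eta).
\end{equation}
This holds also for the pairs $(z,z)$ and $(z',z')$. From now on we stop as well if (\ref{eq:T}) fails. Note that $\int\kappa\,dt\lesssim1$.

{\em Step 2: columns.} Use the pair $(z,z)$. Let $v$ be column $b$ of $\Gamma$, and put $f_b=\cD(vv^*)=\cT_-E_{bb}$. Then $\|f_b\|_2^2=\sum_e\|P_ev\|^4$, and the component of $f_b$ along the identity has norm $O(B^{-1/2}/\eta)$.

The drift of $Qf_b$ has norm $\lesssim\kappa\|f_b\|_2+\Lambda_1^2\eta^{-3/2}$. With $y=\sum_e\|P_ev\|^2P_e$, its quadratic variation has rate
\[
\lesssim\langle y,\cT_-f_b\rangle\lesssim\kappa\|f_b\|_2^2+B^{-1}\eta^{-3}.
\]
Initially $\|f_b\|_2^2\lesssim1/N$, and $\Lambda_1^2\lesssim\Lambda$ throughout. Let $\mu(t)$ be the squared $L^p$ norm of the running maximum of the stopped process $\|f_b\|_2$. The Burkholder--Davis--Gundy inequality gives
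\[
\mu\le C_p\Lambda^2/\eta+C_p\int\kappa\mu\,dt .
\]
By Gronwall's inequality, $\|f_b\|_2^2\prec\Lambda^2/\eta$.

{\em Step 3: entries.} The quadratic variation of $\Gamma_{ab}$ has rate $\lesssim\|f_a\|_2\|f_b\|_2$, so its martingale part is $\prec\Lambda$.

The drift of $\cD\Gamma$ is $-2\cT_+(Z^2\cD\Gamma)$. Interpolating between (\ref{eq:T}) and Schur's test bounds the $\ell^p$ norm of $\cT_+$ by $CB^{-2c/p}/\eta$ for $p\ge2$. The integral of this is $o(1)$. Gronwall's inequality gives $|\cD\Gamma|_\infty\prec B^{1/p}\Lambda$ for every $p$, so $|\cD\Gamma|_\infty\prec\Lambda$.

Every entry in (\ref{eq:dGamma}) now has drift $\prec\Lambda/\eta$, whence $|\Gamma|_\infty\prec\Lambda$. The same holds for $\Gamma'$, so overwhelmingly we never stop. This proves the first bound in (\ref{eq:local}).

{\em Step 4: the other bounds.} For $f\in\fD$, expand $\langle f,\cD(YfY')\rangle$ using $Y=1+2\operatorname{Re}(zR\Gamma R)$. Schur's test bounds it by $C\|f\|_2^2/\eta$. For traceless $f$, (\ref{eq:T}) with arbitrarily small $\gamma$ shows that it is $\prec(1+\Lambda/\eta)\|f\|_2^2$. Integrating over the circle and taking adjoints gives (\ref{eq:mix}).

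The matrix $\Pi\Gamma\Pi$ has drift $\prec\Lambda\eta^{-2}$. Its matrix quadratic variations have rate $\lesssim\max_e\|P_e\Gamma\Pi\|^2\eta^{-2}\prec N\Lambda^2\eta^{-2}$. Hence $\|\Pi\Gamma\Pi\|\prec\eta^{-1/2}+\Lambda/\eta$, which gives the last bound in (\ref{eq:local}).

Finally, put $\Delta=\cD G-1$. In terms of $G$ the flow reads
\begin{equation}\label{eq:dG}
dG=\tfrac12(G-1-G\Delta G)\,dt+\tfrac i{\sqrt2}\sum_e(GP_eG-P_e)\,d\beta_e .
\end{equation}
By Cauchy's estimate, $G^2-1=2z\partial_zG$ has entries $\prec\Lambda/\eta$. So $\tr G$ has drift $-\frac12\tr\Delta(G^2-1)\prec B\Lambda^2/\eta$, and quadratic variation of rate $\prec B\Lambda^2/\eta^2$. Integration gives $\tr(G-1)\prec N+1/\eta$.
\end{proof}

\subsection{The fluctuation tensor}

The covariance of the phase noise is $\cK=\sum_eP_e\otimes P_e$. We subtract an orthogonally invariant tensor from it:
\[
W_{abcd}=\sum_e(P_e)_{ab}(P_e)_{cd}-\frac1B\left(2\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}\right).
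\]
Any splitting of the four legs into two pairs turns $W$ into a map on matrices of the form
\begin{equation}\label{eq:KR}
W=\mathsf K+B^{-1}\mathsf R .
\end{equation}
Here $\mathsf R$ is a bounded combination of the identity map and transposition. Up to transposition, $\mathsf KX$ is either $Q\cD X$ or $\sum_e\tr(P_eX)P_e-2B^{-1}(\tr X)1$. In each case $\mathsf K=\cD\mathsf K\cD$ is self-adjoint, it is bounded in $\|\cdot\|_2$ and in $|\cdot|_\infty$, and $\mathsf K1\in\{0,-\Pi\}$.

\begin{lemma}\label{lem:W}
In any real orthonormal eigenbasis of $V$, all entries of $W$ are $\prec B^{-3/2}$.
\end{lemma}

\begin{proof}
We bound a weighted sum of squares of the entries, as is done for quadratic overlaps in \cite{CES}. We run (\ref{eq:dG}) from $\eta=1/N$ down to $\eta_0=B^{-1+\varepsilon_1}$. In this range $\Lambda^2\lesssim1/(B\eta)$ and $\theta\lesssim\theta_0:=B^{-\varepsilon_1/2}$.

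Let $W_0=W$. Let $W_1$ be any contraction of two legs of $W$ with $G$ or $\bar G$, and let $W_2$ be any further such contraction of the two remaining legs. For $j=0,1$ put
\[
q_j=\langle W_j,(Y\otimes\dots\otimes Y)W_j\rangle .
\]
Each factor $G$ or $Y$ has its own spectral parameter, of modulus $e^{-\eta}$. Write $\|\cdot\|_\rho$ for the Hilbert--Schmidt norm of a tensor after $\rho^{1/2}$ is applied to every leg. By Poisson's formula, a uniform bound $q_j\prec\Psi$ implies $\|W_j\|_\rho^2\prec\Psi$. The entry bounds on $\rho$ give
\[
\|\cK\|_\rho^2\prec B+B^2\Lambda^4\lesssim\eta^{-2}.
\]

{\em Initial values.} Let $\eta=1/N$. The invariant part of $W$ also has squared weighted norm $\prec\eta^{-2}$, so $q_0\prec B$. Next, $\|\mathsf KG\|_2^2+\|\Delta\|_2^2\prec N$ and $\tr\mathsf KG\prec N$. By (\ref{eq:mix}) and (\ref{eq:KR}), $q_1\prec N/\eta+B^{-1}\eta^{-3}\lesssim B$ and $W_2\prec N$.

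{\em Coefficients of the flow.} Let $\mathsf b$ be the drift in (\ref{eq:dG}). By Lemma~\ref{lem:local},
\begin{equation}\label{eq:drift}
\|\rho^{-1/2}\mathsf b\rho^{-1/2}\|\prec\theta/\eta,\qquad
\|\rho^{-1/2}\mathsf b\rho^{-1/2}\|_2\prec1/\eta .
\end{equation}
The noise coefficients of $G$, $\bar G$ and $Y$ are bounded combinations of matrices $aP_ea$, with $a\in\{1,G,\bar G\}$. Each $a$ commutes with $\rho$ and satisfies $|a|\lesssim\rho$. By (\ref{eq:mix}),
\begin{equation}\label{eq:noise}
\sum_e|\tr P_e\rho^{1/2}X\rho^{1/2}|^2\prec\frac\theta\eta\|X\|_2^2+\frac1B|\tr\rho X|^2\prec\frac1\eta\|X\|_2^2 .
\end{equation}
It\^o's formula for $W_2$, $q_0$ and $q_1$ produces only the following terms.

\begin{enumerate}
\item A contracted resolvent gives $W_j$ a drift of weighted norm $\prec\|W_{j-1}\|_\rho/\eta$. It gives noise coefficients whose squared weighted norms sum to $\prec\|W_{j-1}\|_\rho^2/\eta$. These are (\ref{eq:drift}) and (\ref{eq:noise}).

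\item The covariation of the two resolvents in $W_2$ has rate $\lesssim\|W\|_\rho\|\cK\|_\rho\prec\|W\|_\rho/\eta$.

\item As a function of one weight, $q_j=\tr\sigma Y$, with $\sigma\ge0$ and $\tr\sigma\rho\le\|W_j\|_\rho^2$. By (\ref{eq:drift}) this weight gives drift $\prec\theta\|W_j\|_\rho^2/\eta$. By the first bound in (\ref{eq:noise}) and $1/(B\eta)\le\theta$, it gives quadratic variation of rate $\prec\theta\|W_j\|_\rho^4/\eta$.

\item The covariation of two weights acts on the two legs by maps $X\mapsto a\cD(aXa')a'$. Split $\cD$ into $Q\cD$ and the trace part. The first contributes $\prec\theta\|W_j\|_\rho^2/\eta$, by (\ref{eq:mix}). The second contracts the two legs with $aa'$. By the product rule it contributes $\prec\sup\|W_{j+1}\|_\rho^2/(B\eta^2)$, with the supremum taken at scale $\eta/2$.

\item The covariation of $W_1$ with a weight contributes $\prec\|W_0\|_\rho\|W_1\|_\rho/\eta$. This follows from Cauchy--Schwarz, item 1, and
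\[
\sum_e(aP_ea)^*\rho^{-1}(aP_ea)\lesssim a^*(\cD\rho)a\prec\rho/\eta .
\]
\end{enumerate}

{\em Iteration.} Suppose that $q_0,q_1\prec\Psi$ down to scale $\eta_0/2$, where $\Psi\ge B$. Integrating the terms above, we obtain in turn
\[
|W_2|^2\prec\Psi,\qquad q_0\prec\Psi_0:=B+\theta_0^{1/2}\Psi,\qquad q_1\prec(\Psi_0\Psi)^{1/2}.
\]
The first holds down to $\eta_0/2$ and the other two down to $\eta_0$. So $\Psi$ can be replaced by $(B\Psi)^{1/2}+\theta_0^{1/4}\Psi$, at the cost of doubling the smallest scale. Starting from a trivial polynomial bound, a bounded number of rounds gives $q_0\prec B^{1+\varepsilon_1}$ at a scale $\eta\asymp\eta_0$.

Choose the arguments of the four spectral parameters to match any four eigenvalues. The square of the corresponding entry of $W$ is then $\lesssim\eta_0^4q_0\prec B^{-3+5\varepsilon_1}$. Since $\varepsilon_1$ is arbitrary, the lemma follows.
\end{proof}

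\section{Summing the long orbits}\label{sec:method}

\subsection{A commutation identity}

For Hermitian $H$ and a function $F$ of a symmetric unitary matrix, put
\[
X_HF(V)=\frac d{ds}F\big(e^{isH/2}Ve^{isH^T/2}\big)\Big|_{s=0}.
\]
For real symmetric $H$ we have $X_HG=\frac i2(GHG-H)$. The Laplacian in the phases is $\cL=\sum_eX_{P_e}^2$, and $\E_\Sigma\cL F=0$ for every smooth $F$.

Let $\Omega_s$ and $\Omega_a$ be the sums of $X_H^2$ over orthonormal bases of the real symmetric and the imaginary antisymmetric matrices. Define
\[
A=-\frac2B(\Omega_s+\Omega_a).
\]
This is a multiple of the Casimir operator of $U(B)$, so it commutes with every $X_H$. The fields in $\Omega_a$ generate orthogonal conjugations of $V$. On symmetric functions of the eigenphases $\lambda_j$, $-A$ generates Dyson's circular Brownian motion \cite{Dyson}:
\begin{equation}\label{eq:dyson}
A=-\frac2B\sum_j\partial_{\lambda_j}^2-\frac1B\sum_{j\ne l}\cot\frac{\lambda_j-\lambda_l}2\,\partial_{\lambda_j}.
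\end{equation}
This operator is symmetric with respect to the COE.

Write $X_{ab}$ for $X_H$ with $H=(E_{ab}+E_{ba})/2$, and put $\cW=\sum W_{abcd}X_{ab}X_{cd}$. The definition of $W$ says that $\cL=\cW+\frac2B(X_1^2+\Omega_s)$. Call a monomial $F=p_{m_1}\cdots p_{m_s}$ {\em balanced\/} if $\sum m_i=0$. Then $X_1F=0$, and $X_1$ commutes with all the fields. Since $A$ commutes with $\cL$, for every $k$ we have
\begin{equation}\label{eq:key}
\E_\Sigma A^kF=\E_\Sigma(A+\cL)^kF=\E_\Sigma\Big(\cW-\frac2B\Omega_a\Big)^kF .
\end{equation}
We now show that each of the $k$ factors on the right gains a power of $B$.

\subsection{Evaluation of diagrams}

A {\em diagram\/} is a multigraph whose nodes have degree four. Each node carries $W$, and each line carries a product of factors $G$ and $\bar G$. Circles without nodes are allowed and stand for traces. The value of a diagram is the contraction of all indices. The next bound uses the acyclic ordering idea of Mingo and Speicher \cite{MS}.

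\begin{lemma}\label{lem:diagram}
Let $B^{-1+\varepsilon}\lesssim\eta\lesssim B^{-\varepsilon}$. There is $c_1=c_1(\varepsilon)>0$ such that every fixed connected diagram with $l$ nodes and one resolvent on each line has value $\prec B\,(B^{-c_1}/\eta)^l$.
\end{lemma}

\begin{proof}
Write each line as $\rho^{1/2}C\rho^{1/2}$ with $\|C\|\lesssim1$, and absorb the factors $\rho^{1/2}$ into the nodes. Put $\vartheta=B^{-\varepsilon/4}$, so that $\theta^{1/2}\lesssim\vartheta$. A weighted node has four properties.

\begin{itemize}
\item[(a)] As a map from two legs to two, it has norm $\prec\vartheta/\eta$. This follows from (\ref{eq:KR}), (\ref{eq:mix}) and $\|\mathsf K-Q\mathsf KQ\|\lesssim N^{-1/2}$.

\item[(b)] As a map from one leg to three, it has norm $\prec\vartheta/\eta$. Indeed, by Schur's test the part $\cK$ has squared norm
\[
\lesssim\|\rho\|\max_e\sum_{e'}\prod_{i=1}^3\|P_e\rho_iP_{e'}\|\prec\eta^{-1}(1+\Lambda/\eta).
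\]
The invariant part has norm $\prec B^{-1/2}\eta^{-3/2}$.

\item[(c)] Contracting two legs with a matrix $X$ leaves a matrix of operator norm $\prec\|X\|/\eta$. This follows from (\ref{eq:KR}) and $|\rho^{1/2}X\rho'^{1/2}|_\infty\prec\|X\|$.

\item[(d)] Joining two legs by a line leaves a matrix of operator norm $\prec\vartheta/\eta$. This follows from $\|\mathsf KG-\mathsf K1\|\prec\Lambda$ and the bound on $\Pi\rho\Pi$.
\end{itemize}

Place a root of degree two on some line. Decompose the diagram into its 2-connected blocks, counting loops as blocks. The blocks form a rooted tree. All degrees are even, so there are no bridges. Each cut node therefore has two legs in each of two blocks, and it is the parent of the block farther from the root. Call the other nodes {\em inner\/}.

Open a block at its parent, obtaining two terminals. If the block is not a loop, an $st$-numbering \cite{LEC} orders it from one terminal to the other so that every node has an earlier and a later neighbour. The matrix of the block is then a composition of node maps tensored with identities. Working from the leaves to the root, an inner node costs $\vartheta/\eta$ by (a) and (b), and a cut node costs $1/\eta$ by (c). The final trace at the root costs $B$.

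It remains to count the factors $\vartheta$. Call a node {\em good\/} if it is inner or is the parent of a loop. Let there be $g$ good nodes; each supplies a factor $\vartheta$, by (d) in the second case. Call a cut node a {\em link\/} if its child block is a double line to another cut node.

Any remaining cut node has a child block with an inner node or with at least two children. There are at most $g$ blocks of each kind, because each leaf of the tree supplies its own good node. So at most $3g$ nodes are not links, and the links form at most $3g$ chains.

On a chain of $\ell$ links we may use (a) instead of (c), paying $\sqrt B$ once to pass between the two matrix norms. With $\ell_0=2/\varepsilon$, the chain thus supplies $\vartheta^{(\ell-\ell_0)_+}$. Since
\[
l\le3(1+\ell_0)g+\sum_{\rm chains}(\ell-\ell_0)_+,
\]
the total power of $\vartheta$ is at least $l/(3+3\ell_0)$.
\end{proof}

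\begin{proposition}\label{prop:powers}
Let $F=p_{m_1}\cdots p_{m_s}$ be balanced, with $0<|m_i|\le d\le B$. For fixed $s\ge1$ and $k$,
\begin{equation}\label{eq:micro}
\E_\Sigma A^kF\lesssim B^{s+1+k/2}.
\end{equation}
There is also $c\in(0,\varepsilon]$, depending only on $\varepsilon$, such that
\begin{equation}\label{eq:meso}
\E_\Sigma A^kF\lesssim B^{3s}(dB^{-c})^k\qquad\text{if }B^\varepsilon\le d\le B^{1-\varepsilon}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\eta=1/B$ for (\ref{eq:micro}) and $\eta=1/d$ for (\ref{eq:meso}). By Cauchy's formula, $F$ is an integral, of bounded mass, of diagrams consisting of $s$ circles. Apply the operator on the right of (\ref{eq:key}).

The operator $\cW$ adds a node, by the formula for $X_HG$. A diagram is unchanged when $V$ and all the tensors $W$ are rotated together. Hence $\Omega_a$ acts as the orthogonal Casimir operator on the legs of the nodes. Its terms involving a single leg are scalars of size $O(B)$. A term involving two legs either exchanges them, or joins them by an identity line and joins the two line ends that were attached to them.

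We obtain a bounded number of diagrams. Each has $l$ nodes and coefficient $O(B^{-j})$, where $j$ counts the two-leg operations and $l+j\le k$.

Let a diagram have $r$ circles and $y$ other components. Let $x$ be the sum, over lines and circles, of the number of resolvents beyond the first. Adding a node increases neither $x+r$ nor $y+r$. A two-leg operation increases each by at most one. Hence
\[
x+r\le s+j,\qquad y+r\le s+j,\qquad y\le l .
\]

At $\eta=1/B$ we still have $\tr\rho\prec B$, because $Y$ grows by at most a factor $O(\eta'/\eta)$ when the scale decreases from $\eta'$ to $\eta$. Evaluate the diagram in the eigenbasis and use Lemma~\ref{lem:W}. Its contribution is
\[
\prec B^{-j}B^{-3l/2}B^{2l+x+r}\le B^{s+k/2}.
\]
This proves (\ref{eq:micro}).

For (\ref{eq:meso}), the product rule leaves one resolvent on each line at cost $\eta^{-x}$; an identity line is an average of resolvents. By Lemma~\ref{lem:diagram} and $1/B\le\eta$, the contribution is
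\[
\prec B^{y+r-j}\eta^{-x}(B^{-c_1}/\eta)^l\le B^s\eta^{-y-l}B^{-c_1l}.
\]
If $l\ge k/4$, this is at most $B^{2s}d^kB^{-c_1k/4}$. Otherwise it is at most $B^sd^{k/2}$.
\end{proof}

\subsection{Expansion in traces}

From now on $n\le(1-\delta)B$. Put $\Phi_t=e^{-tA}|p_n|^2$. The semigroup is Markov, so $0\le\Phi_t\le B^2$.

We write (\ref{eq:dyson}) in terms of traces, as is usual for the Calogero--Sutherland operator \cite{AMOS}. With $\partial_m=\partial/\partial p_m$ and $p_0=B$,
\[
BA=\sum_{m\ne0}(B|m|+m^2)p_m\partial_m+\sum_{ab>0}|a+b|\,p_ap_b\partial_{a+b}+2\sum_{a,b\ne0}ab\,p_{a+b}\partial_a\partial_b .
\]
We treat the $p_m$, $m\neq0$, as free variables. Define Wick ordering by
\[
{:}F{:}=\exp\Big(-2\sum_{m>0}m\partial_m\partial_{-m}\Big)F .
\]
Equivalently, replace $p_m,p_{-m}$ with $p_m+i\xi_m,\ p_{-m}+i\bar\xi_m$, and average over independent complex Gaussians with $\E|\xi_m|^2=2m$.

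Then $A\,{:}F{:}={:}\tilde AF{:}$, where $\tilde A$ is obtained by substituting $p_m+2|m|\partial_{-m}$ for $p_m$. For $a,b>0$, the terms $p_a\partial_{-b}\partial_{a+b}$ have total coefficient $(4-4)b(a+b)$. The terms $\partial_{-a}\partial_{-b}\partial_{a+b}$ have total coefficient $(4-8+4)ab(a+b)$. The conjugate terms cancel likewise, as do the terms $Bm^2\partial_m\partial_{-m}$. What remains is
\begin{multline}\label{eq:tildeA}
B\tilde A=\sum_{m\ne0}(B|m|+m^2)p_m\partial_m
+\sum_{ab>0}\big(|a+b|\,p_ap_b\partial_{a+b}+2ab\,p_{a+b}\partial_a\partial_b\big)\\
+4\sum_{m>0}m^3\partial_m\partial_{-m}.
\end{multline}
Therefore $\Phi_t$ is a finite sum
\begin{equation}\label{eq:expansion}
\Phi_t=c_t^0+\sum_{s\ge2}\frac1{s!}\sum_{\mathbf m}c_t(\mathbf m)\,{:}p_{m_1}\cdots p_{m_s}{:}
\end{equation}
with $c_t$ symmetric. Here $\mathbf m$ runs over balanced lists of $s$ nonzero integers. The {\em degree\/} $d=\frac12\sum|m_i|$ of each list is at most $n$.

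\begin{lemma}\label{lem:coeff}
With $C_0=2/\delta$, uniformly in $t\ge0$, $s$ and $\mathbf m$,
\[
c_t(\mathbf m)\lesssim B^{1+\delta_{d,n}}\,s!\,(C_0/B)^s\,e^{-\delta dt/2}.
\]
\end{lemma}

\begin{proof}
By (\ref{eq:tildeA}), with unchanged entries of the list suppressed,
\begin{multline*}
-B\dot c(\mathbf m)=\Big(2Bd+\sum_im_i^2\Big)c(\mathbf m)
+2\sum_{\substack{i<j\\ m_im_j>0}}|m_i+m_j|\,c(m_i+m_j,\dots)\\
+2\sum_i\sum_{\substack{a+b=m_i\\ ab>0}}ab\,c(a,b,\dots)+4\sum_{m>0}m^3c(m,-m,\mathbf m).
\end{multline*}
We compare $c$ with the weight
\[
w(\mathbf m)=\min_{I\subset\{1,\dots,s\}}|I|!\,(C_0/B)^{|I|}\prod_{i\notin I}|m_i|^{-1}.
\]
Let $I$ attain the minimum for $\mathbf m$. Replace $c$ by $w$ in the last three sums. We bound each new weight by a suitable choice of subset, and measure it in units of $w(\mathbf m)$.

\begin{itemize}
\item If $i,j\notin I$, leave the merged entry outside the subset. These terms total at most $2d^2-\sum m_i^2$.
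\item If $i$ or $j$ lies in $I$, put the merged entry in the subset only when both do. The subset loses one element, which costs $B/(C_0|I|)$. These terms total at most $2dB/C_0$.
\item When $m_i$ is split, leave $b$ outside the subset and put $a$ in it exactly when $i\in I$. These terms total at most $2\sum m_i^2$.
\item Finally, $w(m,-m,\mathbf m)\le m^{-2}w(\mathbf m)$.
\end{itemize}

Let $\alpha_d(t)$ be $e^{\delta dt/2}$ times the maximum of $|c_t|/w$ in degree $d$. Since $2d(1-d/B-1/C_0)\ge\delta d$, its upper derivative satisfies
\[
\dot\alpha_d\le-\frac{\delta d}2\alpha_d+\frac4B\sum_{d'>d}d'\alpha_{d'} .
\]
Initially $\alpha_n\le B^2$, and $\alpha_d=0$ for $1\le d<n$. Put $J_d=d\int_0^\infty\alpha_d\,dt$. Then $J_n\le2B^2/\delta$, and $J_d\le\frac8{\delta B}\sum_{d'>d}J_{d'}$ for $d<n$. Hence $\sum_dJ_d\lesssim B^2$.

It follows that $\alpha_d\le\frac4B\sum_{d'}J_{d'}\lesssim B$ for $d<n$, while $\alpha_n\le B^2$. Bounding $w$ by the choice $I=\{1,\dots,s\}$ finishes the proof.
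\end{proof}

The same differential equation, for the empty list, shows that $c_t^0$ is polynomially bounded for $t\le1$.

\begin{lemma}\label{lem:trunc}
For every $\nu$ there is $s_0$ with the following property. Fix $\gamma>0$, let $B^{-3/5}\le t\le1$, and let $F_t$ be the part of (\ref{eq:expansion}) with $s\le s_0$ and $d\le B^\gamma/t$, including the constant. Then $\Phi_t-F_t\prec B^{-\nu}$ under every admissible $\E_\Sigma$. If $t\ge B^{-\varepsilon}$, this holds in the COE too.
\end{lemma}

\begin{proof}
Put $\Xi=\sum_{m>0}|p_m|e^{-\delta tm/8}$. Cauchy--Schwarz, Parseval's identity and (\ref{eq:local}) give
\[
\Xi\prec t^{-1/2}(N+1/t)\lesssim B^{9/10}.
\]
In the COE case, $\Xi\prec t^{-2}\le B^{2\varepsilon}$.

Use Lemma~\ref{lem:coeff}, keeping a factor $e^{-\delta dt/4}$ in reserve. Insert $1\le e^{2s}\prod_ie^{-s|m_i|/B}$, and use the Gaussian form of Wick ordering. The terms with $s$ factors then have total modulus at most
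\[
B^2(C/B)^s\Big(\Xi+\Big\|\sum_m|\xi_m|e^{-t'm}\Big\|_{L^s}\Big)^s,\qquad t'=\frac{\delta t}8+\frac sB .
\]
By Gaussian concentration, the $L^s$ norm is
\[
\lesssim t'^{-3/2}+\sqrt s/t'\lesssim t^{-3/2}+\sqrt{B/t}\lesssim B^{9/10}.
\]
So, overwhelmingly and for all $s$ at once, these terms total at most $B^{2-s/20}$. Those with $d>B^\gamma/t$ carry the further factor $e^{-\delta B^\gamma/4}$.
\end{proof}

\subsection{Reduction to short orbits}

For a function $u$ of $t$, put
\[
\mathcal E_ku=\sum_{j=1}^k(-1)^{j-1}\binom kj\,u(jB^{-\varepsilon}).
\]
This equals $u(0)$ when $u$ is a polynomial of degree less than $k$. Extrapolation back to time zero is in the spirit of the reverse heat flow of \cite{EPRSY}. There it rests on a smooth density of the matrix entries; here it rests on (\ref{eq:key}).

\begin{proposition}\label{prop:reduction}
Let $u(t)=\E\Phi_t$ on the Fourier graph. For every $\nu$ and every sufficiently large fixed $k$,
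\[
\E|p_n|^2=\mathcal E_ku+O(B^{-\nu}).
\]
\end{proposition}

By Lemma~\ref{lem:trunc}, the right-hand side involves, up to the same error, only orbits of period at most $B^{2\varepsilon}$.

\begin{proof}
The operator $e^{-hA}$ averages over $V\mapsto g_hVg_h^T$, where $g_h$ is Brownian motion on $U(B)$:
\[
dg=iB^{-1/2}\sum_HHg\,d\beta_H-\tfrac12g\,dh,\qquad g_0=1 .
\]
Here $H$ runs over an orthonormal Hermitian basis. The law of $g_h$ is invariant under conjugation by $R$. Hence
\[
\E\,e^{-hA}F=\E\,\E_{\Sigma_h}F,\qquad\Sigma_h=g_h\Sigma_0g_h^T .
\]
By (\ref{eq:mart}), $\|g_h-1\|\prec\sqrt h$. The matrix $\Sigma_h$ has drift $-(1+1/B)\Sigma_h$, and its entries have quadratic variation of rate $O(1/B)$. So $\Sigma_h$ is overwhelmingly admissible for $h\le B^{-\varepsilon/2}$. Proposition~\ref{prop:powers} and Lemma~\ref{lem:trunc} therefore apply to $\E\,e^{-hA}$.

Call an interval {\em regular\/} if $u$ is within $O(B^{-\nu})$ of a polynomial of degree less than $k$ on it. By (\ref{eq:micro}), $u^{(k)}\lesssim B^{3+k/2}$ on $[0,B^{-11/20}]$. Taylor's theorem makes this interval regular for large $k$.

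Next let $B^{-3/5}\le t\le B^{-\varepsilon}$ and $0\le h\le tB^{c/4}$. Lemma~\ref{lem:trunc} with $\gamma=c/4$ gives
\[
u(t+h)=\E\,e^{-hA}F_t+O(B^{-\nu}).
\]
By (\ref{eq:meso}), the $k$th derivative in $h$ of the first term is $\lesssim B^{C}(B^{-3c/4}/t)^k$. The exponent $C$ depends on $s_0$ but not on $k$. The Taylor remainder is $O(B^{C-ck/2})$, so $[t,tB^{c/4}]$ is regular for large $k$.

A bounded number of regular intervals thus leads from $0$ to $[B^{-\varepsilon},kB^{-\varepsilon}]$, with consecutive ones sharing an interval of the form $[t,2t]$. Two polynomials of degree less than $k$ that differ by $O(B^{-\nu})$ on $[t,2t]$ also differ by $O(B^{-\nu})$ at $0$. So all the approximating polynomials take the value $u(0)+O(B^{-\nu})$ at $0$. Apply $\mathcal E_k$ to the last of them.
\end{proof}

\subsection{The final formula}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\varepsilon<\epsilon/30$ and $M=B^{2\varepsilon}$, so that $M<n$. For $m\le M$ we have $p_m\prec m$, both on the graph and in the COE. By Lemmas~\ref{lem:coeff} and~\ref{lem:trunc}, at the times $t=jB^{-\varepsilon}$, $1\le j\le k$,
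\begin{equation}\label{eq:quadratic}
\Phi_t=c_t^0+\sum_{m=1}^Mc_t(m,-m)\big(|p_m|^2-2m\big)+r_t .
\end{equation}
The terms with $s$ factors and degree at most $M$ are $\prec B^{1-s}M^{2s}$. Hence $r_t$ has $L^2$ norm $O(B^{-2+13\varepsilon})$ in both ensembles.

Let $a_m$ be $\mathcal E_k$ applied to $t\mapsto c_t(m,-m)$. By Lemma~\ref{lem:coeff}, $a_m\lesssim1/B$. The COE is stationary, so $\E_{\rm COE}\Phi_t=\chi(n)$. Subtract the two expectations of (\ref{eq:quadratic}) and use Proposition~\ref{prop:reduction}:
\[
\E|p_n|^2-\chi(n)=\sum_{m=1}^Ma_m\big(\E|p_m|^2-\chi(m)\big)+O(B^{-2+13\varepsilon}).
\]
Since $\chi(m)=2m+O(m^2/B)$, Lemma~\ref{lem:short} turns this into
\begin{equation}\label{eq:almost}
\E|p_n|^2=\chi(n)-a_1-2a_2+O(B^{-3/2+10\varepsilon}).
\end{equation}

It remains to find $a_m$ for $m=1,2$. The vector fields $\cV_m=-i\sum_je^{im\lambda_j}\partial_{\lambda_j}$ satisfy $\cV_mp_l=lp_{l+m}$. So the functional $\omega_m(F)=\E_{\rm COE}\cV_m\cV_{-m}F$ vanishes on constants, and
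\begin{equation}\label{eq:omega}
\omega_m(|p_l|^2)=-l^2\big(\chi(l+m)+\chi(l-m)-2\chi(l)\big).
\end{equation}

Integration by parts gives $\E_{\rm COE}\cV_mF=-\frac B{2m}\E_{\rm COE}(F\,Ap_m)$ for either sign of $m$. Applying this twice, we find $\omega_m(F)=B^2\,\E_{\rm COE}(v_mF)$. Here $v_m$ is a polynomial of bounded degree, with bounded coefficients, in finitely many traces. The same is true of $A^kv_m$.

By the symmetry of $A$, the $k$th derivative of $t\mapsto\omega_m(\Phi_t)$ is therefore $O(B^4)$. For large $k$, $\mathcal E_k$ recovers its value at $0$ up to $O(1)$. Also, $\omega_m(r_t)\lesssim B^{13\varepsilon}$ by Cauchy--Schwarz. For $l\le M$, the right-hand side of (\ref{eq:omega}) is $-m^2B^2\delta_{l,m}+O(l^3)$, because $\chi(0)=B^2$. Applying $\omega_m$ and $\mathcal E_k$ to (\ref{eq:quadratic}) thus gives
\[
\omega_m(|p_n|^2)=-m^2B^2a_m+O(B^{13\varepsilon}).
\]
On the other hand, (\ref{eq:omega}) and (\ref{eq:coe}) give
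\[
\omega_m(|p_n|^2)=-m^2n^2K''(\tau)/B+O(1/B).
\]
Hence $a_m=\tau^2K''(\tau)/B+O(B^{-2+13\varepsilon})$ for $m=1,2$. Inserting this and (\ref{eq:coe}) into (\ref{eq:almost}), we obtain
\[
K_N(n)=K(\tau)-\Big(\frac16+3\Big)\frac{\tau^2K''(\tau)}{B^2}+O(B^{-5/2+10\varepsilon}),
\]
which is (\ref{eq:main}).
\end{proof}

\section{Conclusions, comparison with \cite{B06} and open questions}\label{sec:concl}

Theorem~\ref{thm:main} confirms the answer of \cite{B06} on the whole range $0<\tau<1$ considered there. Everything that scheme omits, overcounts or discards as subleading has a combined effect of order $B^{-2}$. This is smaller than the corrections of order $B^{-1}$ present in its individual third-order diagrams. Our argument controls the total; it does not exhibit the cancellation diagram by diagram.

The coefficient $19/6$ has two sources. The part $1/6$ is already present in the COE. The part $3=1+2$ appears because an orbit of period one or two is its own reversal, and so lacks the partner that doubles the diagonal approximation. The profile $\tau^2K''(\tau)$ is the Fourier counterpart of the correction $(x^2R_2(x))''$ to the two-point function predicted in \cite{KM}. On the graph it has the opposite sign to that for a diffusive conductor, since the short orbits reduce the fluctuations of the level density.

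We have not treated $\tau\ge1$. The essential use of $n\le(1-\delta)B$ is in Lemma~\ref{lem:coeff}, where the decay rate $2d(1-d/B)$ of the comparison argument vanishes at the Heisenberg time. A substitute for that lemma at larger degrees is the missing step towards a formula like (\ref{eq:main}) beyond it.

\end{document}
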